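\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\A}{\mathbf A}\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}\newcommand{\p}{\mathfrak p}
\newcommand{\wo}{\mathbin{\widehat\otimes}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\Aut}{Aut}

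\title{Multiplicities of Hecke eigenvalues over quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a real or imaginary quadratic field, and let $\p\nmid 6$ be a split prime. We prove that the eigenvalues of $T_\p$ on cohomological cusp forms for $\PGL_2/F$ of fixed level have multiplicities bounded independently of the weight. Over any number field, we show that a form of given weight and tame level is determined, up to boundedly many possibilities, by its components at all but one of the places above a totally split prime $p\ge5$, provided that these components are principal series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we bound the multiplicities of the eigenvalues of a single Hecke operator on spaces of Bianchi modular forms, and of Hilbert modular forms over real quadratic fields, by a constant which does not depend on the weight.

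This is the non-archimedean counterpart of the multiplicity problem for the Laplacian on an arithmetic surface. The trace formula meets the same obstacle in both problems: a principal series representation has Plancherel measure zero, and one saves only a logarithm (see \cite[\S1.1]{CS}). For $T_p$ on classical forms of weight $k$, this gives the bounds $o(k)$ of Serre \cite{Ser} and $O(k/\log k)$ of Murty and Sinha \cite{MS}. Sardari \cite{Sar} showed that the eigenvalue $0$ has bounded multiplicity, and Calegari and Sardari \cite{CS} showed that for odd $p$ it occurs for only finitely many non-CM forms of even weight and given level.

Behind the latter results is the fact that $k$ and $a_p$ essentially determine the local $p$-adic Galois representation, while global deformation rings and Hecke algebras are finite over local deformation rings \cite{AC,Pan,PT}. Over a larger field, this principle needs the eigenvalues at \emph{every} place above $p$. With one eigenvalue over a quadratic field, it leads to the bound $O(k)$ in parallel weight $k$. For Bianchi forms this saves nothing, because the whole space has dimension $O(k)$ by a theorem of Fu \cite{Fu}, which followed work of Finis--Grunewald--Tirao \cite{FGT}, Marshall \cite{Mar} and Hu \cite{Hu}. We know of no better bound in the literature.

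Write $S_k(U)$ for the direct sum of the spaces $(\Pi^\infty)^U$, where $\Pi$ runs over the cuspidal automorphic representations of $\PGL_2(\A_F)$ of weight $k$ (see \S\ref{sec:notation}). Our first theorem is a special case of Corollary~\ref{cor:single}.

\begin{theorem}\label{thm:quadratic}
Let $F$ be a real or imaginary quadratic field, let $\p\nmid6$ be a split prime, and let $U=U^\p\times\PGL_2(\cO_{F,\p})$ be a compact open subgroup of $\PGL_2(\A_F^\infty)$. There is a constant $C$ such that, for every weight $k$, every eigenvalue of $T_\p$ on $S_k(U)$ has multiplicity at most $C$.
\end{theorem}

In the real quadratic case, the two components of the weight may vary independently. The general result allows any number field, and any ramification at the places where the local component is prescribed.

\begin{theorem}\label{thm:main}
Let $F$ be a number field, and let $p\ge5$ be a prime which splits completely in $F$. Fix $\iota:\overline\Q_p\cong\C$, and use it to identify the embeddings $F\hookrightarrow\C$ with the places above $p$. Partition these places into two non-empty sets $\Sigma$ and $T$, and let $U^\Sigma\subset\PGL_2(\A_F^{\infty,\Sigma})$ be a compact open subgroup. For a weight $k$ and a tuple $\pi=(\pi_v)_{v\in\Sigma}$ of irreducible principal series representations of $\PGL_2(\Q_p)$, set
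\[ m(k,\pi)=\sum_\Pi\dim(\Pi^{\infty,\Sigma})^{U^\Sigma}, \]
where $\Pi$ runs over the cuspidal representations of weight $k$ with $\Pi_v\cong\pi_v$ for all $v\in\Sigma$. Then there is a constant $C$, independent of $k$ and $\pi$, such that
\[ m(k,\pi)\le C\,\frac{\prod_{v\in T}(k_v+1)}{\min_{v\in T}(k_v+1)}. \]
In particular, if $T$ consists of one place, then $m(k,\pi)\le C$.
\end{theorem}

The new feature is the denominator, which is gained at places where nothing is prescribed. We do not settle the multiplicity problem in general. We say nothing about non-split primes or non-trivial central characters, our constants are not explicit, and for $[F:\Q]\ge3$ our bound for a single Hecke operator still grows with $k$.

\subsection{An overview of the argument}
Suppose that $F$ is quadratic, with $\Sigma=\{\p\}$ and $T=\{\overline\p\}$. Fix $k_\p$ and $\pi_\p$, and cut out the corresponding part of completed homology. The result is a complex over the Iwasawa algebra of a compact open subgroup of $\PGL_2(F_{\overline\p})$, from which one recovers the forms of every weight $k_{\overline\p}$. Its homology is torsion. If $F$ is imaginary, this is because there are no cusp forms with $k_{\overline\p}\ne k_\p$. If $F$ is real, it is because $\pi_\p$ is not square-integrable. (Calegari and Emerton \cite{CE} used the scarcity of automorphic forms to prove torsion statements of this kind.) Fu's theorem then bounds $m(k,\pi)$ as $k_{\overline\p}$ varies.

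The constant in this bound depends on $(k_\p,\pi_\p)$. For Bianchi forms the bound is therefore empty, as only one value of $k_{\overline\p}$ matters. It would not be enough to bound the number of generators and relations either, as the modules $\Z_p\br{x}/(f)$ show.

Our remedy is to put all of these complexes into one Noetherian family. In \S\ref{sec:res}, we deduce from Pa\v{s}k\=unas's theory of blocks \cite{Pa13,PT} that they are specializations of a single complex, whose coefficients lie in a finite algebra over a power series ring. That theory was applied to products of copies of $\GL_2(\Q_p)$ in \cite{GN,Hu,Pan}. As in \cite{ACC}, we keep the entire complex and not just its homology, so that we only need vanishing theorems with rational coefficients. In \S\ref{sec:ranks}, we prove that Fu's estimate is uniform in any such family, even though the fields of definition of its members are unbounded. The two results are combined in \S\ref{sec:proof}, and some consequences are given in \S\ref{sec:app}.

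\subsection{Notation}\label{sec:notation}
For an even integer $n\ge0$, let $V_n$ be the self-dual representation $\Sym^n\otimes\det^{-n/2}$ of $\PGL_2$. A \emph{weight} is a tuple $k$ of even non-negative integers, indexed by the embeddings $F\hookrightarrow\C$, and $V_k$ is the corresponding tensor product. A cuspidal representation $\Pi$ has weight $k$ if $H^*(\mathfrak g,K_\infty^\circ;\Pi_\infty\otimes V_k)\ne0$. (The classical weight is $k+2$.) We write $k=(k_\Sigma,k_T)$. For any non-empty tuple $k=(k_i)$ of non-negative integers, we set
\[ \Delta(k)=\prod_i(k_i+1),\qquad \varepsilon(k)=\Delta(k)/\min_i(k_i+1). \]

The letter $L$ denotes a finite extension of $\Q_p$, with ring of integers $\cO_L$, uniformizer $\varpi$ and residue field $\F_L$. If $G$ is a $p$-adic Lie group, then $\Sm(G)$ is the category of smooth representations of $G$ on $p$-power torsion $\Z_p$-modules. All $\Ext$ groups are taken in this category. We write $X^\vee$ for the Pontryagin dual of $X$, and homomorphisms of compact modules are always continuous. An object $X$ of $\Sm(G)$ is \emph{admissible} if $X^\vee$ is finitely generated over the Iwasawa algebra of a compact open subgroup, and \emph{locally finite} if it is a union of subobjects of finite length. Restriction to an open subgroup preserves injectives.

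\section{Preliminaries on the cohomology of locally symmetric spaces}

Until the end of \S\ref{sec:proof}, we work in the setting of Theorem~\ref{thm:main}. For $v\mid p$, put $G_v=\PGL_2(\Q_p)$ and $K_v=\PGL_2(\Z_p)$, and let $G_\Sigma$, $K_\Sigma$ be the products over $\Sigma$. Let
\[ H=\prod_{v\in T}\ker\bigl(\SL_2(\Z_p)\to\SL_2(\F_p)\bigr). \]
As $p$ is odd, $H$ is an open subgroup of $\prod_{v\in T}G_v$. Shrinking $U^\Sigma$ can only increase $m(k,\pi)$, so we assume that $U^\Sigma=U^p\times H'$, with $U^p$ neat and $H'$ open in $H$. We set
\[ G=G_\Sigma\times H',\qquad K=K_\Sigma\times H'. \]

\subsection{Types and coefficient systems}\label{sec:types}
For each irreducible principal series $\pi_v$, the theory of types \cite{BK,Hen} provides an irreducible smooth representation $\tau_v$ of $K_v$ and an endomorphism $\varphi_v$ of $\cInd_{K_v}^{G_v}\tau_v$ with the following properties.
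\begin{itemize}
\item If $\pi'$ is smooth and irreducible, then $\dim\Hom_{K_v}(\tau_v,\pi')\le1$, and this space is zero unless $\pi'$ lies in the Bernstein component of $\pi_v$.
\item The cokernel of $\varphi_v$ is $\pi_v$.
\end{itemize}
For example, if $\pi_v$ is unramified with Hecke eigenvalue $a$, then $\tau_v$ is trivial and $\varphi_v=T_v-a$. Using $\iota$, we regard these objects as being defined over a sufficiently large field $L$, which depends on $\pi$. Put
\[ \tau=\bigotimes_{v\in\Sigma}\tau_v,\qquad\sigma_v=\tau_v\otimes V_{k_v},\qquad \sigma=\Bigl(\bigotimes_{v\in\Sigma}\sigma_v\Bigr)\otimes V_{k_T}. \]
Then $\varphi_v$ acts on $\cInd\sigma_v=V_{k_v}\otimes\cInd\tau_v$ with cokernel $\pi_v\otimes V_{k_v}$. We choose invariant $\cO_L$-lattices in each $\sigma_v$ and in $V_{k_T}$, denote lattices by a superscript $\circ$, and scale $\varphi_v$ so that it preserves $\cInd\sigma_v^\circ$.

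For $I\in\Sm(G)$, define the $L$-vector space
\[ M(\sigma,I)=\Hom_K(\sigma^\circ,I)^\vee[1/p]. \]
By Frobenius reciprocity, the $\varphi_v$ give commuting endomorphisms of this functor. If $I^\bullet$ is a complex, we write $\Kos(k,\pi,I^\bullet)$ for the total complex of the Koszul complex of $(\varphi_v)_{v\in\Sigma}$ acting on $M(\sigma,I^\bullet)$, with homological numbering. A quasi-isomorphism between bounded below complexes of $K$-injective objects is a homotopy equivalence over $K$. It therefore induces a quasi-isomorphism on $\Kos(k,\pi,-)$.

\subsection{Completed cohomology}
Let $D=\PGL_2(F_\infty)/K_\infty^\circ$, and let $Y(U)=\PGL_2(F)\backslash(D\times\PGL_2(\A_F^\infty))/U$. We put
\[ H^i(k,\pi)=\Hom_{K_\Sigma}\Bigl(\tau,\varinjlim_{K'\subset K_\Sigma}H^i(Y(U^\Sigma K'),V_k\otimes L)\Bigr). \]

\begin{lemma}\label{lem:complex}
There is a bounded below complex $C^\bullet$ of $K$-injective objects of $\Sm(G)$, whose cohomology is admissible and vanishes in large degrees, with the following property. For all $k$ and $\pi$, the space $H_i(M(\sigma,C^\bullet))$ is dual to $H^i(k,\pi)$, compatibly with the $\varphi_v$.
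\end{lemma}

\begin{proof}
As in \cite{NT} and \cite[\S2.1]{ACC}, give $\PGL_2(\A_F^\infty)$ the discrete topology, and form $\widetilde Y=\PGL_2(F)\backslash(D\times\PGL_2(\A_F^\infty))/U^p$. The group $G$ acts on $\widetilde Y$, and $K$ acts freely, with quotient $Y(U^pK)$. The singular cochains of $\widetilde Y$ with values in $\Q_p/\Z_p$ are therefore injective $\Z[K]$-modules. Let $C^\bullet$ be the subcomplex of smooth $p$-power torsion vectors. Passing to such vectors is right adjoint to an exact functor, so the terms of $C^\bullet$ are $K$-injective.

We have $H^i(C^\bullet)=\varinjlim_{K'}H^i(Y(U^pK'),\Q_p/\Z_p)$, which is admissible by \cite{Em06}. Finally, $\Hom_K(\sigma^\circ,C^\bullet)$ is the direct limit over $n$ of the cochain complexes of $Y(U^pK)$ with coefficients in $(\sigma^\circ/p^n)^\vee$. Its dual thus computes $H_*(Y(U^pK),\sigma^\circ)$, with the usual action of Hecke operators. Since $V_k$ is self-dual, the lemma follows.
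\end{proof}

\subsection{Rational cohomology}
Let $q$ be the number of archimedean places of $F$, and put
\[ h(k,\pi)=\dim_LH_q(\Kos(k,\pi,C^\bullet)). \]

\begin{prop}\label{prop:compare}
There is a constant $C_0$, independent of $k$ and $\pi$, such that
\[ m(k,\pi)-C_0\le h(k,\pi)\le C_0\,(m(k,\pi)+1). \]
\end{prop}

\begin{proof}
We use Harder's description of the cohomology \cite{Har}. For a cuspidal $\Pi$ of weight $k$, the space $H^*(\mathfrak g,K_\infty^\circ;\Pi_\infty\otimes V_k)$ has dimension $2^q$, and its lowest non-zero degree is $q$. Hence the cuspidal subspace of $H^*(k,\pi)$ vanishes in degrees less than $q$. The $\varphi_v$ act semisimply on it. Their common kernel has total dimension $2^qm(k,\pi)$, and dimension at least $m(k,\pi)$ in degree $q$.

We claim that the codimension of the cuspidal subspace is at most a constant $c$. The remaining cohomology comes from quadratic characters (when $k=0$) and from the boundary. Up to semisimplification, the boundary cohomology is a sum of representations parabolically induced from algebraic Hecke characters $\chi$. Each occurs with bounded multiplicity, and $\chi$ has one of $2^{[F:\Q]}$ infinity types determined by $k$. If $\chi$ contributes to $H^*(k,\pi)$, then its conductor away from $\Sigma$ is bounded in terms of $U^\Sigma$, and for each $v\in\Sigma$ there are at most two possibilities for $\chi_v|_{\Z_p^\times}$. So the number of such $\chi$ is bounded. The contribution of each is bounded as well, by the first property of $\tau_v$. This proves the claim.

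Consider the spectral sequence which computes the homology of $\Kos(k,\pi,C^\bullet)$ from the Koszul homology $E^2_{i,j}$ of the spaces $H_j(M(\sigma,C^\bullet))$. Only the common generalized kernel of the $\varphi_v$ contributes to it, so $h(k,\pi)\le2^{|\Sigma|}(2^qm(k,\pi)+c)$. The term $E^2_{0,q}$ is dual to the common kernel of the $\varphi_v$ on $H^q(k,\pi)$. No differential leaves it, and those which enter it come from rows $j<q$, whose total dimension is at most $2^{|\Sigma|}c$. Thus $h(k,\pi)\ge m(k,\pi)-2^{|\Sigma|}c$.
\end{proof}

\begin{prop}\label{prop:scarce}
Fix $k_\Sigma$ and $\pi$. There is a sequence of tuples $k_T$, with $\min_{v\in T}k_v\to\infty$, along which $m(k,\pi)/\Delta(k_T)\to0$.
\end{prop}

\begin{proof}
Suppose first that $F$ is not totally real. The weight of a cuspidal representation takes the same value at complex conjugate embeddings \cite{BW}. Moreover, the set of weights of cuspidal representations is stable under $\Aut(\C)$ \cite[Thm.~3.13]{Clo}. This group is transitive on the embeddings of $F$. So, given $w\in T$, there is a place $w'\ne w$ above $p$ such that $m(k,\pi)=0$ whenever $k_w\ne k_{w'}$. We may use any sequence with $k_w\ne k_{w'}$.

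Now suppose that $F$ is totally real; note that $F\ne\Q$. For fixed $f\in C_c^\infty(G_\Sigma)$, the trace formula \cite[Thm.~6.1]{Art} gives
\[ \sum_{\Pi\text{ of weight }k}\dim(\Pi^{\infty,\Sigma})^{U^\Sigma}\operatorname{tr}\Pi_\Sigma(f)=c\,f(1)\Delta(k)+O_f(1), \]
with $c$ independent of $f$ and $k$. Indeed, apart from the identity, only finitely many totally elliptic conjugacy classes contribute. Each is regular at every real place, so the character of $V_k$ is bounded on it.

We conclude by the argument of DeGeorge and Wallach \cite{DW}. We may assume that $\bigotimes_v\pi_v$ is unitary. Let $\phi$ be the diagonal matrix coefficient of a smooth unit vector; it is not square-integrable. For a compact open subset $\Omega\ni1$ of $G_\Sigma$, put $N_\Omega=\int_\Omega|\phi|^2$, $g=N_\Omega^{-1}\overline\phi\,1_\Omega$ and $f=g^**g$. Then $f$ has non-negative trace on every unitary representation and trace at least $1$ on $\bigotimes_v\pi_v$, while $f(1)=N_\Omega^{-1}$. So $\limsup m(k,\pi)/\Delta(k)\le c/N_\Omega$ as $\Delta(k)\to\infty$, and $N_\Omega$ can be made arbitrarily large.
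\end{proof}

\section{Ranks of matrices over Iwasawa algebras}\label{sec:ranks}

\subsection{Statements}
In this section, let $t=|T|$ and $\Lambda=\Z_p\br H$. For $k\in\Z_{\ge0}^t$, let $W_k=\bigotimes_i\Sym^{k_i}\Q_p^2$. If $A$ is a matrix over a ring which acts on an $L$-vector space $W$, then $\rank(A\mid W)$ denotes the rank over $L$ of the induced map between powers of $W$.

\begin{theorem}\label{thm:uniform}
Let $R=\Z_p\br{x_1,\dots,x_s}$, and let $E$ be an $R$-algebra, not necessarily commutative, which is finitely generated as an $R$-module. Let $A$ be a matrix over $E\wo\Lambda$, and let $e\ge1$. There is a constant $C$ with the following property. For every $L$, and every continuous representation $N$ of $E$ on an $L$-vector space of dimension at most $e$, there is an integer $r(N)$ such that
\[ \bigl|\rank(A\mid N\otimes W_k)-r(N)\Delta(k)\bigr|\le C\varepsilon(k)\qquad\text{for all }k. \]
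\end{theorem}

For one fixed $N$, this amounts to \cite[Thm.~1.4]{Fu}. What we need is that $C$ depends neither on $N$ nor on $L$.

We recall the results on enveloping algebras that we use. Let $\mathcal U$ be the enveloping algebra of $\mathfrak{sl}_2(\Z_p)^t$, filtered by the submodules $F_\beta$ of elements of multidegree at most $\beta\in\Z_{\ge0}^t$. For $\lambda\in\Z_p^t$, let $\mathcal U_\lambda$ be the quotient in which the $i$th Casimir element equals $\lambda_i$. A hat denotes $p$-adic completion. The map $g\mapsto\exp(\log g)$ defines a continuous homomorphism $\Lambda\to\widehat{\mathcal U}$, which is compatible with the actions on $W_k$.

\begin{theorem}[Ardakov--Wadsley, Fu]\label{thm:Fu}\leavevmode
\begin{enumerate}
\item For every $\lambda\in\Z_p^t$, the map $\Lambda\to\widehat{\mathcal U}_\lambda$ is injective.
\item The $\Z_p$-module $\mathcal U_\lambda$ is free, and $F_\beta\mathcal U_\lambda$ is a direct summand of rank $\Delta(\beta)^2$. The ring $\overline\F_p\otimes\mathcal U_\lambda$ is a domain.
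\item If $\lambda$ is the infinitesimal character of $W_k$, then $F_k\mathcal U_\lambda$ maps isomorphically onto the image of $\widehat{\mathcal U}_\lambda$ in $\End(W_k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first part is \cite[Thm.~1.5]{Fu}, and also follows from \cite{AW}. The second holds because the associated graded ring of $\mathcal U_\lambda$ is a tensor power of $\Z_p[e,f,h]/(h^2+4ef)$; see \cite[Lem.~3.3]{Fu}. The third is \cite[Prop.~3.4]{Fu}.
\end{proof}

\subsection{A single element}
The group $H$ is uniform. Choose minimal topological generators $g_1,\dots,g_{3t}$, and put $b^\alpha=\prod_j(g_j-1)^{\alpha_j}$. Every element of $\cO_L\otimes\Lambda$ has a unique expansion $\sum_\alpha c_\alpha b^\alpha$ with $c_\alpha\in\cO_L$, and this ring is a domain. The dimension count at the end of the next proof is Fu's \cite[\S3]{Fu}.

\begin{lemma}\label{lem:single}
For every $n$, there is a constant $C(n)$ with the following property. Let $L$ be arbitrary, and let $\delta=\sum c_\alpha b^\alpha\in\cO_L\otimes\Lambda$ have a unit coefficient $c_\alpha$ with $|\alpha|\le n$. Then
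\[ \rank(\delta\mid L\otimes W_k)\ge\Delta(k)-C(n)\varepsilon(k)\qquad\text{for all }k. \]
\end{lemma}

\begin{proof}
Let $I\subset\Lambda$ be the open subgroup of elements with $p\mid c_\alpha$ for all $|\alpha|\le n$. Let $I(\lambda,j)$ be the kernel of $\Lambda\to\mathcal U_\lambda/p^j$. For fixed $\lambda$, these closed subgroups decrease to $0$, by Theorem~\ref{thm:Fu}(1). As $\Lambda$ is compact, $I(\lambda,j)\subset I$ for some $j$. Since $I(\lambda,j)$ depends only on $\lambda$ modulo $p^j$, and $\Z_p^t$ is compact, one value of $j$ works for every $\lambda$. We fix this $j$.

By flatness, the kernel of $\cO_L\otimes\Lambda\to\cO_L\otimes\mathcal U_\lambda/p^j$ is contained in $\cO_L\otimes I$, so it does not contain $\delta$. The image of $\Lambda$ in $\mathcal U/p^j$ is compact and discrete, hence finite. It therefore lies in the image of $F_\beta$ for some $\beta=(b,\dots,b)$ with $b\ge1$. The integer $b$ depends only on $n$.

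We show that $C(n)=2tb$ works. If some $k_i<b$, then $\Delta(k)\le b\,\varepsilon(k)$ and there is nothing to prove. Otherwise, let $\lambda$ be the infinitesimal character of $W_k$. In $\cO_L\otimes\widehat{\mathcal U}_\lambda$, write $\delta=\delta_0+p^j\delta_1$, where $\delta_0\in\cO_L\otimes F_\beta\mathcal U_\lambda$. Then $\delta_0$ is not divisible by $p^j$.

Let $u\in\cO_L\otimes F_{k-\beta}\mathcal U_\lambda$ be an element not divisible by $\varpi$. As $\F_L\otimes\mathcal U_\lambda$ is a domain, $u\delta_0$ is not divisible by $p^j$. It lies in $\cO_L\otimes F_k\mathcal U_\lambda$, which Theorem~\ref{thm:Fu}(3) identifies with the image $\mathcal E$ of $\cO_L\otimes\widehat{\mathcal U}_\lambda$ in $\End_L(L\otimes W_k)$. The image of $u\delta$ is congruent to that of $u\delta_0$ modulo $p^j\mathcal E$, and so it is non-zero.

It follows that the left ideal generated by $\delta$ in $\End_L(L\otimes W_k)$ has dimension at least $\Delta(k-\beta)^2$. Its dimension is $\Delta(k)$ times the rank of $\delta$, so
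\[ \rank(\delta\mid L\otimes W_k)\ge\Delta(k)\prod_i\Bigl(1-\frac b{k_i+1}\Bigr)^2\ge\Delta(k)-2tb\,\varepsilon(k).\qedhere \]
\end{proof}

\subsection{Families}
Let $B$ be a finitely generated commutative $R[1/p]$-algebra, and put $\Lambda_B=B\otimes_RR\br H$. The ring $B$ is Jacobson. The residue field $L_y$ of a closed point $y$ is finite over $\Q_p$, and $R$ maps continuously to its ring of integers. We write $\delta\mapsto\delta_y$ for the specialization map $\Lambda_B\to L_y\otimes\Lambda$.

\begin{prop}\label{prop:family}
Let $A$ be a matrix over $\Lambda_B$. There is a constant $C$, and for each closed point $y$ an integer $r(y)$, such that
\[ \bigl|\rank(A_y\mid L_y\otimes W_k)-r(y)\Delta(k)\bigr|\le C\varepsilon(k)\qquad\text{for all $y$ and $k$.} \]
\end{prop}

\begin{proof}
By Noetherian induction, we may assume that $B$ is a domain, and it suffices to treat the points $y$ in some non-empty open subset of $\operatorname{Spec}B$.

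As an $R$-module, $R\br H$ is the product of the $Rb^\alpha$. Tensoring with a finitely generated $R$-module commutes with products. So $\Lambda_B$ is the set of series $\delta=\sum c_\alpha b^\alpha$ whose coefficients $c_\alpha\in B$ span a finitely generated $R$-module. This module is then spanned by the $c_\alpha$ with $|\alpha|\le n$, for some $n=n(\delta)$. If $\delta\ne0$, the condition $\delta_y\ne0$ defines a non-empty open set. For $y$ in this set, the largest of the $|c_\alpha(y)|$ is attained with $|\alpha|\le n$, because $R$ maps to the integers of $L_y$. Dividing by this coefficient and applying Lemma~\ref{lem:single}, we find that
\begin{equation}\label{eq:generic}
\rank(\delta_y\mid L_y\otimes W_k)\ge\Delta(k)-C(n(\delta))\,\varepsilon(k)\qquad\text{whenever }\delta_y\ne0.
\end{equation}

Any two of these open sets meet, and each $L_y\otimes\Lambda$ is a domain. Hence $\Lambda_B$ is a domain. It is left and right Noetherian, since it is generated by finitely many central elements over $R\br H\cong\Z_p\br{\Z_p^s\times H}$. It therefore has a skew field of fractions.

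Let $A$ have $l$ columns, and rank $r$ over this skew field. By linear algebra and clearing of denominators, there are matrices $X,X',Z,Z'$ over $\Lambda_B$ and non-zero elements $\delta,\delta'\in\Lambda_B$ such that
\[ X'AX=\delta\cdot1_r,\qquad AZ=0,\qquad Z'Z=\delta'\cdot1_{l-r}. \]
Suppose that $\delta_y$ and $\delta'_y$ are non-zero. On $(L_y\otimes W_k)^l$, the rank of $A_y$ is at least $r$ times the rank of $\delta_y$, and its nullity is at least $l-r$ times the rank of $\delta'_y$. Together with \eqref{eq:generic}, this gives the required inequality with $r(y)=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Ranks do not change when $L$ is enlarged, and they are additive in $N$. The $x_i$ are central in $E$, so we may assume that each $x_i$ has a single eigenvalue $\xi_i\in\varpi\cO_L$ on $N$. Put
\[ R'=\Z_p\br{z_1,\dots,z_s},\qquad E'=(R'\wo E)/\bigl((z_1-x_1)^e,\dots,(z_s-x_s)^e\bigr). \]
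Then $E'$ is a finite $R'$-module, and $N$ is a representation of $E'$ on which $z_i$ acts as the scalar $\xi_i$.

For $1\le j\le e$, there is a finitely generated commutative $R'[1/p]$-algebra $B_j$ which carries a universal $R'$-algebra homomorphism $E'\to M_j(B_j)$. The homomorphism
\[ E\wo\Lambda\to E'\otimes_{R'}R'\br H\to M_j(\Lambda_{B_j}) \]
turns $A$ into a matrix $A^{(j)}$ over $\Lambda_{B_j}$. If $\dim N=j$, then a basis of $N$ determines a homomorphism $B_j\to L$, and so a closed point $y$. The action of $A$ on $N\otimes W_k$ is the extension of scalars of the action of $A^{(j)}_y$ on $L_y\otimes W_k$. It remains to apply Proposition~\ref{prop:family}, with $R'$ in place of $R$, to $A^{(1)},\dots,A^{(e)}$.
\end{proof}

\section{A Noetherian family of complexes}\label{sec:res}

\subsection{Statements}
We return to the complex $C^\bullet$ of Lemma~\ref{lem:complex}. This section is occupied by the proof of the following theorem.

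\begin{theorem}\label{thm:family}
There exist an algebra $E$ as in Theorem~\ref{thm:uniform}, an integer $e$, integers $n_i\ge0$, and $n_{i-1}\times n_i$ matrices $A_i$ over $E\wo\Z_p\br{H'}$, with the following property. For every $(k_\Sigma,\pi)$ there is a continuous representation $N$ of $E$, of dimension at most $e$ over $L$, such that for every $k_T$ the complex $\Kos(k,\pi,C^\bullet)$ is quasi-isomorphic to
\[ \cdots\xrightarrow{A_3}(N\otimes V_{k_T})^{n_2}\xrightarrow{A_2}(N\otimes V_{k_T})^{n_1}\xrightarrow{A_1}(N\otimes V_{k_T})^{n_0}. \]
\end{theorem}

We need the following facts about $G_v=\PGL_2(\Q_p)$, for $p\ge5$.

\begin{theorem}\label{thm:local}\leavevmode
\begin{enumerate}
\item An object of $\Sm(G_v)$ is locally finite if and only if it is a union of admissible subobjects.
\item An injective object of the category of locally finite representations is injective in $\Sm(G_v)$.
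\item The category of locally finite representations is a product of blocks, each with finitely many irreducible objects. If $J$ is the sum of the injective envelopes of the irreducible objects of a block, then the profinite ring $\End(J^\vee)$ is a finite module over its centre, and the centre is Noetherian.
\item Let $\pi_v$ be an irreducible principal series over a sufficiently large $L$. The universal unitary completion of $\pi_v\otimes V_n$ is admissible (possibly zero). If $\Theta$ is its unit ball, then $\Theta\otimes_{\cO_L}\overline\F_p$ has length at most $4$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two parts are \cite[Thm.~2.3.8]{Em10} and \cite[Cor.~5.18]{Pa13}. For the third, see \cite{Pa13} or \cite[Thm.~1.1]{PT}. In the fourth, a non-zero completion is admissible and absolutely irreducible by \cite{BB}, supplemented by \cite{BE} in the ordinary case and by \cite{Pa09} when the two inducing characters coincide. The bound on the length then follows from \cite[Thm.~1.4]{CDP}.
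\end{proof}

\subsection{A resolution of completed cohomology}
Fix $v\in\Sigma$. An admissible representation $X$ of $G$ is a union of admissible representations of $G_v$, namely its invariants under compact open subgroups of the other factors. So $X$ decomposes according to the blocks for $G_v$, and the summands are stable under $G$. Only finitely many are non-zero, since each has non-zero $p$-torsion invariants under a fixed open pro-$p$ subgroup.

Let $\mathfrak B_v$ be the finite set of blocks which occur in $H^*(C^\bullet)$. Let $J_v$ be the sum of the injective envelopes of their irreducible objects, and put $P_v=J_v^\vee$. Write $E_v=\End(P_v)$, with centre $Z_v$. We define
\[ P=\mathop{\widehat\bigotimes}_{v\in\Sigma}P_v,\qquad E=\mathop{\widehat\bigotimes}_{v\in\Sigma}E_v,\qquad Q=P\wo\Z_p\br{H'},\qquad J=Q^\vee\in\Sm(G). \]
Each $Z_v$ is a finite product of complete Noetherian local rings with finite residue fields. Hence $E$ is a finite algebra over a power series ring over $\Z_p$.

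By Theorem~\ref{thm:local}(2), $P_v$ is projective over the Iwasawa algebra of any compact open subgroup of $G_v$. It follows that $P_v$ and $E_v$ are $p$-torsion free, and that $J$ is injective over any compact open subgroup of $G$ which is a product of subgroups of the factors.

\begin{lemma}\label{lem:end}
We have $\End_G(Q)=E\wo\Z_p\br{H'}$, where $g\in H'$ acts by right multiplication by $g^{-1}$. This ring is left and right Noetherian.
\end{lemma}

\begin{proof}
A compact torsion-free $\Z_p$-module is a product of copies of $\Z_p$, and $\Hom$ commutes with products in its second variable. So, writing $G=G_v\times G'$ and $Q=P_v\wo Q'$, we have
\[ \End_G(Q)=\Hom_{G'}\bigl(Q',\Hom_{G_v}(P_v,P_v\wo Q')\bigr)=\Hom_{G'}(Q',E_v\wo Q')=E_v\wo\End_{G'}(Q'). \]
The formula follows by induction. The ring is finite over an Iwasawa algebra $\Z_p\br{\Z_p^s\times H'}$, and so is Noetherian.
\end{proof}

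Let $\cD\subset\Sm(G)$ consist of the representations which, for each $v\in\Sigma$, are locally finite for $G_v$ with blocks in $\mathfrak B_v$. It is closed under subquotients, and it contains $H^*(C^\bullet)$. It also contains $J$, whose restriction to $G_v$ is a direct sum of copies of $J_v$.

\begin{lemma}\label{lem:acyclic}
Let $X\in\cD$.
\begin{enumerate}
\item We have $\Ext^i_G(X,J)=0$ for $i>0$.
\item If $X\ne0$, then $\Hom_G(X,J)\ne0$.
\item If $X$ is admissible, then $\Hom_G(X,J)$ is a finitely generated $\End_G(J)$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a representation \emph{basic} if it is an external tensor product $\bigotimes_v\rho_v$ over $\F_p$, where $\rho_v$ is an irreducible object of one of the blocks in $\mathfrak B_v$, and $H'$ acts trivially. Basic representations embed in $J$. They are semisimple, because each $\rho_v$ becomes a sum of absolutely irreducible representations over a finite field.

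Every non-zero $X\in\cD$ receives a non-zero map from a basic representation. Indeed, $X^{H'}\ne0$, because $H'$ is pro-$p$. Choose $v\in\Sigma$ and an irreducible $G_v$-subrepresentation $\rho_v$ of $X^{H'}$. Evaluation at a non-zero vector embeds $\Hom_{G_v}(\rho_v,X^{H'})$ in $X$, equivariantly for the other factors of $G$. We may therefore continue with these factors in turn. Consequently, $X$ has a continuous well-ordered filtration whose graded pieces are irreducible summands of basic representations.

By transfinite d\'evissage, it suffices to prove (1) when $X$ is basic. As $J$ is smoothly induced from the representation $P^\vee$ of $G_\Sigma$, we must show that $\Ext^i_{G_\Sigma}(\bigotimes\rho_v,P^\vee)=0$ for $i>0$. We use induction on $|\Sigma|$, the case of one place being Theorem~\ref{thm:local}(2). Write $G_\Sigma=G_v\times G'$ and $P=P_v\wo P'$. On smooth $\F_p$-representations $X'$ of $G'$, consider the contravariant $\delta$-functors
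\[ \Ext^*_{G_\Sigma}(\rho_v\otimes X',P^\vee)\qquad\text{and}\qquad\Hom_{G_v}(\rho_v,J_v)\otimes_{\F_p}\Ext^*_{G'}(X',P'^\vee). \]
They agree in degree $0$, because $P^\vee[p]=J_v[p]\otimes P'^\vee[p]$ and $\rho_v$ is finitely generated.

We claim that both vanish in positive degrees on $X'=\cInd_{K'}^{G'}\F_p$, if $K'$ is a compact open product subgroup. For the second functor, this holds because $P'$ is projective over $\Z_p\br{K'}$. For the same reason, the restriction of $P^\vee$ to $G_v\times K'$ is a summand of the smooth induction from $G_v$ of a direct sum of copies of $J_v$. Such a direct sum is injective among locally finite representations, and hence in $\Sm(G_v)$. So $P^\vee$ is injective in $\Sm(G_v\times K')$, which gives the claim for the first functor. Every $X'$ is a quotient of a direct sum of these compact inductions. Both $\delta$-functors are therefore universal, and so they are isomorphic. Part (1) follows from the inductive hypothesis.

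By (1), the functor $\Hom_G(-,J)$ is exact on $\cD$. An embedding into $J$ of an irreducible subrepresentation of $X$ thus extends to $X$, which proves (2). If $X$ is admissible, then its socle has finite length and embeds in some $J^n$. Any extension of this embedding to $X$ is injective, since every non-zero subobject of $X$ meets the socle. By exactness, $\Hom_G(X,J)$ is a quotient of $\End_G(J)^n$.
\end{proof}

\begin{prop}\label{prop:resolution}
In the derived category of $\Sm(G)$, the complex $C^\bullet$ is isomorphic to a complex $J^\bullet=[J^{n_0}\to J^{n_1}\to\cdots]$, with each $n_i$ finite.
\end{prop}

\begin{proof}
Put $\mathcal R=\End_G(J)$, a Noetherian ring by Lemma~\ref{lem:end}. As $C^\bullet$ has bounded cohomology, it is isomorphic in the derived category to a bounded above complex $X^\bullet$ whose terms are direct sums of objects $\cInd_{K'}^G\Z/p^n$, with $K'$ a compact open product subgroup. These terms are acyclic for $\Hom_G(-,J)$. By Lemma~\ref{lem:acyclic}(1), the natural map
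\[ H_i(\Hom_G(X^\bullet,J))\to\Hom_G(H^i(X^\bullet),J) \]
is an isomorphism. Its target is finitely generated over $\mathcal R$, and is zero for $i<0$. So there is a quasi-isomorphism $F_\bullet\to\Hom_G(X^\bullet,J)$, where $F_\bullet$ is a complex of finite free $\mathcal R$-modules in degrees $i\ge0$.

By adjunction, we obtain a map $X^\bullet\to J^\bullet:=\Hom_{\mathcal R}(F_\bullet,J)$. Applying $\Hom_G(-,J)$ to it gives back our quasi-isomorphism. Since $\Hom_G(-,J)$ is exact on $\cD$, it follows that the maps $H^i(X^\bullet)\to H^i(J^\bullet)$ become isomorphisms after applying this functor. By Lemma~\ref{lem:acyclic}(2), they are isomorphisms.
\end{proof}

\subsection{The modules attached to principal series}
Fix $v\in\Sigma$, and let $\sigma_v$ and $\varphi_v$ be as in \S\ref{sec:types}. Following \cite[\S2]{Pa15}, we consider the compact module
\[ M_v=\Hom_{K_v}(\sigma_v^\circ,J_v)^\vee=(\sigma_v^\circ\otimes_{\Z_p}P_v)_{K_v}. \]
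It has commuting actions of $E_v$ and $\varphi_v$. As $P_v$ is projective over $\Z_p\br{K_v}$, it is $\cO_L$-flat, and its formation is exact in $\sigma_v^\circ$.

\begin{lemma}\label{lem:Mv}
The module $M_v$ is finitely generated over $Z_v$. The endomorphism $\varphi_v$ is injective on it, and $N_v=(M_v/\varphi_vM_v)[1/p]$ has dimension at most $e_v$ over $L$, where $e_v$ depends only on $J_v$.
\end{lemma}

\begin{proof}
The radical of $E_v$ consists of the endomorphisms which kill the socle of $J_v$. Their common kernel is exactly the socle, because $J_v$ is an injective cogenerator of its blocks. So the quotient of $M_v$ by the radical is dual to $\Hom_{K_v}(\sigma_v^\circ,\operatorname{soc}J_v)$, which is finite by admissibility. By Nakayama's lemma, $M_v$ is finite over $E_v$, and hence over $Z_v$.

Let $P_v^*$ be the unitary Banach representation of continuous homomorphisms $P_v\to L$. The continuous dual of $N_v$ is
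\[ \Hom_{G_v}(\cInd\sigma_v/\varphi_v,P_v^*)=\Hom_{G_v}(\pi_v\otimes V_{k_v},P_v^*)=\Hom_{G_v}(\Theta[1/p],P_v^*), \]
with $\Theta$ as in Theorem~\ref{thm:local}(4). The unit ball of $P_v^*$ reduces to $J_v[p]\otimes\F_L$. So the dimension of this space is at most that of $\Hom_{G_v}(\Theta/\varpi,J_v[p]\otimes\F_L)$. This is at most $e_v$, defined as four times the length of $(\operatorname{soc}J_v)\otimes\overline\F_p$.

We next show that $M_v/\varpi$ has no non-zero $Z_v$-submodule of finite cardinality. It is filtered by modules $M(\rho)=\Hom_{G_v}(\cInd\rho,J_v)^\vee$, with $\rho$ an irreducible $\F_p$-representation of $K_v$, so it suffices to treat these. The endomorphism ring of $\cInd\rho$ is a polynomial ring $\F_p[\mathsf T]$, over which $\cInd\rho$ is torsion-free \cite{BL}. As $J_v$ is injective in $\Sm(G_v)$, the module $\Hom_{G_v}(\cInd\rho,J_v)$ is divisible over $\F_p[\mathsf T]$, and so $M(\rho)$ is torsion-free. The largest $Z_v$-submodule of $M(\rho)$ of finite cardinality is stable under $\mathsf T$. It is therefore zero.

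Finally, let $M'$ be the kernel of $\varphi_v$ on $M_v$. Away from finitely many maximal ideals of $Z_v[1/p]$, the map $\varphi_v$ is a surjective endomorphism of a finitely generated module, and hence is injective. So $M'[1/p]$ is finite-dimensional, and $M'$ is finitely generated over $\cO_L$. As $M_v/M'$ is torsion-free, $M'/\varpi$ embeds in $M_v/\varpi$. By the previous paragraph, $M'=0$.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $J^\bullet$ be as in Proposition~\ref{prop:resolution}. By Lemma~\ref{lem:end}, the differentials of the dual complex are matrices $A_i$ over $E\wo\Z_p\br{H'}$. Both $J^\bullet$ and $C^\bullet$ map quasi-isomorphically to an injective resolution of $C^\bullet$, and all three complexes have $K$-injective terms. So $\Kos(k,\pi,C^\bullet)$ is quasi-isomorphic to $\Kos(k,\pi,J^\bullet)$.

Put $M=(\mathop{\widehat\bigotimes}_{v\in\Sigma}M_v)[1/p]$, the tensor product being over $\cO_L$. Then
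\[ M(\sigma,J)=(\sigma^\circ\otimes_{\Z_p}Q)_K[1/p]=M\otimes V_{k_T}. \]
Here $E$ and the $\varphi_v$ act on the first factor, and $\Z_p\br{H'}$ acts on the second in the natural way.

The $p$-power torsion of $M_v/\varphi_vM_v$ has bounded exponent, because $M_v$ is a Noetherian $Z_v$-module. Moreover, completed tensor product with a flat compact $\cO_L$-module is exact. Applying Lemma~\ref{lem:Mv} one place at a time, we see that the Koszul complex of $(\varphi_v)_{v\in\Sigma}$ on $M$ is a resolution of the $E$-module
\[ N=\bigotimes_{v\in\Sigma}N_v. \]
This module does not depend on $k_T$, and its dimension is at most $e=\prod_ve_v$. The resulting map from $\Kos(k,\pi,J^\bullet)$ to the complex in the statement is a quasi-isomorphism.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $E$, $e$ and the $A_i$ be as in Theorem~\ref{thm:family}. Fix $(k_\Sigma,\pi)$, and let $N$ be the corresponding representation of $E$. For every $k_T$, we have
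\[ h(k,\pi)=n_q\dim N\cdot\Delta(k_T)-\rank(A_q\mid N\otimes V_{k_T})-\rank(A_{q+1}\mid N\otimes V_{k_T}). \]
The restriction of $V_{k_T}$ to $H$ is $W_{k_T}$, and $\Z_p\br{H'}\subset\Lambda$. We may thus apply Theorem~\ref{thm:uniform} to $A_q$ and $A_{q+1}$. We obtain an integer $b(k_\Sigma,\pi)$ such that
\[ \bigl|h(k,\pi)-b(k_\Sigma,\pi)\Delta(k_T)\bigr|\le C_1\,\varepsilon(k_T)\qquad\text{for all }k_T, \]
where $C_1$ is independent of $k_\Sigma$ and $\pi$.

Let $k_T$ run through the sequence of Proposition~\ref{prop:scarce}. Then $\varepsilon(k_T)/\Delta(k_T)\to0$, and $h(k,\pi)/\Delta(k_T)\to0$ by the upper bound in Proposition~\ref{prop:compare}. Hence $b(k_\Sigma,\pi)=0$. The lower bound in Proposition~\ref{prop:compare} now gives
\[ m(k,\pi)\le C_0+C_1\,\varepsilon(k_T)\le(C_0+C_1)\,\varepsilon(k_T) \]
for every $k_T$, as required. \qed

\section{Applications}\label{sec:app}

\subsection{A single Hecke operator}

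\begin{cor}\label{cor:single}
Let $F$ be a number field of degree $d\ge2$, and let $\p$ lie above a totally split prime $p\ge5$. Fix a level $U=U^\p\times\PGL_2(\cO_{F,\p})$. There is a constant $C$ such that every eigenvalue of $T_\p$ on $S_k(U)$ has multiplicity at most
\[ C\,\frac{\Delta(k)}{(k_{\max}+1)(k_{\min}+1)}, \]
where $k_{\max}$ and $k_{\min}$ are the largest and smallest components of $k$. This bound is $C$ if $d=2$, and it is $C(n+1)^{d-2}$ in parallel weight $n$.
\end{cor}

\begin{proof}
If $\Pi$ contributes to $S_k(U)$, then $\Pi_\p$ is unramified and generic. It is therefore an irreducible principal series, determined by the eigenvalue of $T_\p$. For each of the $d$ embeddings of $F$, fix an isomorphism $\iota$ which matches it with $\p$, and apply Theorem~\ref{thm:main} with $\Sigma=\{\p\}$. Let $C$ be the largest of the $d$ constants. Given $k$, use an embedding at which $k$ is largest.
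\end{proof}

This proves Theorem~\ref{thm:quadratic}.

\subsection{Hecke fields and Satake parameters}
Write $a_\p(\Pi)$ for the eigenvalue of $T_\p$, and $\Q(\Pi)$ for the field of rationality of $\Pi^\infty$.

\begin{cor}
Let $F$, $\p$, $U$ and $C$ be as in Theorem~\ref{thm:quadratic}, and let $k$ be any weight.
\begin{enumerate}
\item Every $\Pi$ which contributes to $S_k(U)$ satisfies $[\Q(\Pi):\Q(a_\p(\Pi))]\le2C$.
\item All but at most $3C$ of these $\Pi$ have $a_\p(\Pi)\ne0$ and distinct Satake parameters at $\p$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite[Thm.~3.13]{Clo}, the embeddings $\Q(\Pi)\hookrightarrow\C$ which fix $a_\p(\Pi)$ give distinct cuspidal representations of level $U$ with the same eigenvalue. Their weights are permutations of $k$, of which there are at most two. This proves the first part. The exceptions in the second part have $a_\p(\Pi)\in\{0,\pm2\sqrt p\}$.
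\end{proof}

\begin{remark}
Let $F$ be imaginary quadratic. The base changes of the classical newforms of level $\Gamma_0(p)$ and weight $n+2$ give $\gg n$ cuspidal representations of weight $(n,n)$ and fixed level. The component at $\p$ of each is one of the two unramified twists of the Steinberg representation. So Theorem~\ref{thm:main} becomes false if $\Sigma$ is allowed to be empty, or if the $\pi_v$ are allowed to be square-integrable.
\end{remark}

\end{document}
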